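# Standard adaptive finite element methods are instance optimal in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kreuzer and Schedensack proved that the adaptive Crouzeix–Raviart method for the Poisson and Stokes problems is instance optimal in two dimensions with a modified maximum marking strategy. We prove instance optimality in every dimension, for their strategy, for the unmodified maximum strategy, and for Dörfler marking with any bulk parameter $\theta<1$. No coarsening is used. The same counting argument upgrades recent rate-optimality theorems for conforming elements to instance optimality.

## 1. Introduction

An adaptive finite element method (AFEM) is *instance optimal* if, up to constants, each mesh it produces is as accurate as every admissible mesh with a fixed fraction of its number of elements. This implies *rate optimality*, which only asks that algebraic convergence rates be reproduced.

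To my knowledge, the best previous results are the following.

* **Modified maximum marking.** Instance optimality in two dimensions was proved by Diening, Kreuzer and Stevenson [DKS] for conforming linear elements. It was extended by Kreuzer and Schedensack [KS] to Crouzeix–Raviart elements for Poisson and Stokes, and by Innerberger and Praetorius [IP] to conforming elements of any degree. The proofs use the combinatorics of planar bisection. The extension to higher dimensions is stated as open in [KS].
* **Standard maximum marking.** Li [Li] recently proved rate optimality in any dimension for the conforming discretisation of the Poisson problem.
* **Dörfler marking.** Rate optimality for small $\theta$ is classical [St07, CKNS, CFPP]; see [BMS, BM, CPR] for Crouzeix–Raviart elements. Diening and Storn [DS] recently proved rate optimality for every $\theta<1$ for the conforming discretisation of the Poisson problem. Instance optimality was known with an additional coarsening step [BDD].

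Theorem 1 improves the main theorems of [KS] as follows.

1. It holds in every dimension $d\ge2$.
2. It covers the unmodified maximum strategy and Dörfler marking with every $\theta\in(0,1)$. Both cases are new even for $d=2$.
3. For maximum marking with parameter $\mu$, the cardinality constant is $O(\mu^{-1})$ instead of $O(\mu^{-2})$.
4. The constant in front of the total error is $1$.

Theorem 2 gives corresponding results for conforming elements.

The main new ingredient is Proposition 4. It compares the current mesh only with the part of the competing mesh that the algorithm itself is about to create. The idea of charging greedy steps to the captured part of a competitor appears in the analysis of orthogonal matching pursuit [Zh, CDD2].

## 2. Setting and results

### Meshes

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected polyhedral Lipschitz domain with a conforming simplicial mesh $\mathcal T_0$. Fix a bisection rule, which cuts each simplex into two children through the midpoint of a prescribed edge. Let $\mathfrak F$ be the forest of all simplices so generated, and $\mathbb T$ the set of conforming meshes with elements in $\mathfrak F$.

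Let $B(\mathcal T)$ be the set of simplices that were bisected to obtain $\mathcal T$, and put
$$N(\mathcal T)=\#B(\mathcal T)=\#\mathcal T-\#\mathcal T_0 .$$
We write $\mathcal T\le\mathcal T_*$ if $B(\mathcal T)\subset B(\mathcal T_*)$. We use three properties.

* **(M1)** $\mathfrak F$ is shape regular. Thus $h_T:=|T|^{1/d}\approx\operatorname{diam}T\approx2^{-\operatorname{gen}(T)/d}$.
* **(M2)** For each $i\ge 0$, the simplices of generation $id$ form a conforming mesh $\mathcal U_i$.
* **(M3)** Let $\mathcal S_0=\mathcal T_0$, and let $\mathcal S_{j+1}$ be the coarsest conforming refinement of $\mathcal S_j$ in which all simplices of $\mathcal A_j\subset\mathcal S_j$ are bisected. Then $N(\mathcal S_k)\lesssim\sum_{j<k}\#\mathcal A_j$.

These hold for newest vertex bisection under the matching condition, in two dimensions [BDD] and in any dimension [St08]. They hold for an arbitrary $\mathcal T_0$ with the initialisation of [DGS]. Unless stated otherwise, constants in $\lesssim$ and $\approx$ depend only on $\mathcal T_0$ and the bisection rule.

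We denote facets by $F$ and edges by $e$. We put $h_F=\operatorname{diam}F$ and let $t_e$ be a unit tangent of $e$. The set of edges of $\mathcal T$ is $\mathcal E(\mathcal T)$. For $\mathcal M\subset\mathcal E(\mathcal T)$, the mesh $\mathrm{REFINE}(\mathcal T,\mathcal M)$ is the coarsest conforming refinement of $\mathcal T$ having no edge in $\mathcal M$.

### The problems

Gradients and divergences are taken elementwise. Jumps are denoted by $[\cdot]$ and mean traces on boundary facets. Let $r=1$ for Poisson and $r=d$ for Stokes, and let $f\in L^2(\Omega)^r$. Put $V=H^1_0(\Omega)^r$. The Crouzeix–Raviart space $V_{\mathcal T}$ consists of the piecewise affine $\mathbb R^r$-valued functions whose jumps have mean zero on all facets.

For Stokes, $Z\subset V$ and $Z_{\mathcal T}\subset V_{\mathcal T}$ are the divergence-free subspaces, $Q=L^2_0(\Omega)$, and $Q_{\mathcal T}\subset Q$ consists of the piecewise constants. For Poisson, $Z=V$, $Z_{\mathcal T}=V_{\mathcal T}$, and all pressure terms are omitted.

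The solutions $(u,p)\in Z\times Q$ and $(u_{\mathcal T},p_{\mathcal T})\in Z_{\mathcal T}\times Q_{\mathcal T}$ are defined by
$$(\sigma,\nabla v)=(f,v)\quad(v\in V),\qquad(\sigma_{\mathcal T},\nabla v)=(f,v)\quad(v\in V_{\mathcal T}),$$
where $\sigma=\nabla u+p\,\mathrm{Id}$ and $\sigma_{\mathcal T}=\nabla u_{\mathcal T}+p_{\mathcal T}\mathrm{Id}$.

Let $h$ be the mesh-size function of $\mathcal T$ and $\Pi$ the $L^2$ projection onto piecewise constants. The total error and the indicators are
$$\operatorname{err}(\mathcal T)^2=\|\nabla(u-u_{\mathcal T})\|^2+\|p-p_{\mathcal T}\|^2+\|h(f-\Pi f)\|^2,$$
$$\eta_{\mathcal T}^2(e)=\sum_{T\supset e}h_T^2\|f\|_T^2+\sum_{F\supset e}h_F\|[\nabla u_{\mathcal T}]t_e\|_F^2 .$$
For $d=2$ these are exactly the quantities of [KS]. We write $\eta_{\mathcal T}^2(\mathcal M)=\sum_{e\in\mathcal M}\eta_{\mathcal T}^2(e)$ and $\eta_{\mathcal T}^2=\eta_{\mathcal T}^2(\mathcal E(\mathcal T))$.

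### The algorithm

The AFEM solves on $\mathcal T_k$, computes $\eta_k=\eta_{\mathcal T_k}$, marks $\mathcal M_k\subset\mathcal E_k=\mathcal E(\mathcal T_k)$, and sets $\mathcal T_{k+1}=\mathrm{REFINE}(\mathcal T_k,\mathcal M_k)$. We consider three strategies.

**(a) Maximum marking**, $\mu\in(0,1]$. Mark the edges with $\eta_k^2(e)\ge\mu\max_{e'}\eta_k^2(e')$, or any nonempty subset of them.

**(b) Modified maximum marking** [DKS, KS], $\mu\in(0,1]$. The *tail* of $e$ is the set of edges that disappear in $\mathrm{REFINE}(\mathcal T_k,\{e\})$. Edges are examined in turn. An examined edge is marked if the part of its tail outside the tails of previously marked edges carries at least $\mu\max_{e'}\eta_k^2(\operatorname{tail}e')$.

**(c) Dörfler marking**, $\theta\in(0,1)$. Choose $\mathcal M_k$ with $\eta_k^2(\mathcal M_k)\ge\theta\eta_k^2$ and with cardinality minimal up to a fixed factor $C_{\rm mark}$.

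The only property of (a) and (b) that we use is
$$\eta_k^2(\mathcal E_k\setminus\mathcal E_{k+1})\ge\mu\,\#\mathcal M_k\,\max_e\eta_k^2(e).\tag{1}$$
For (b) it holds because the new parts of the tails are disjoint subsets of $\mathcal E_k\setminus\mathcal E_{k+1}$, and each edge belongs to its own tail.

**Theorem 1.** *Let $d\ge2$, and consider the Crouzeix–Raviart AFEM for the Poisson or Stokes problem with strategy (a), (b) or (c). There is a constant $C$, depending only on $\mathcal T_0$, the bisection rule and the marking parameters, such that for all $f$, all $k$ and all $\mathcal T\in\mathbb T$,*
$$C\,\#\mathcal T\le\#\mathcal T_k\quad\Longrightarrow\quad\operatorname{err}(\mathcal T_k)\le\operatorname{err}(\mathcal T).\tag{2}$$
*For (a) and (b) one can take $C\lesssim1/\mu$.*

This contains the statement in [KS], which counts $\#(\mathcal T\setminus\mathcal T_0)$. That number is comparable to $\#\mathcal T$ unless $\mathcal T=\mathcal T_0$, and the case $\mathcal T=\mathcal T_0$ follows from Lemma 7.

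For conforming Lagrange elements of degree $\nu$ we use the usual elementwise residual estimator, and the oscillation in $\operatorname{err}$ is taken with respect to polynomials of degree $\nu-1$. Here the meshes come from two-dimensional newest vertex bisection with the matching condition, or from [DGS] in any dimension.

**Theorem 2.** *For the conforming AFEM for the Poisson problem, (2) holds, with $C$ depending also on $\nu$, in these cases:*

1. *any degree, Dörfler marking with any $\theta\in(0,1)$, and one bisection per marked element;*
2. *degree one, standard elementwise maximum marking with any $\mu\in(0,1]$, and the refinement of [Li]: marked elements are bisected for a fixed number of generations, enough to create a vertex inside each facet.*

Section 8 also treats variable coefficients and nonsymmetric problems for small $\theta$.

## 3. Facts about bisection

**Lemma 3.**

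1. *For $\mathcal T,\mathcal T'\in\mathbb T$, the partitions $\mathcal T\wedge\mathcal T'$ and $\mathcal T\vee\mathcal T'$ with bisected sets $B(\mathcal T)\cap B(\mathcal T')$ and $B(\mathcal T)\cup B(\mathcal T')$ are conforming. Their elements belong to $\mathcal T\cup\mathcal T'$.*
2. *The adaptive meshes satisfy $N(\mathcal T_k)\lesssim\sum_{j<k}\#\mathcal M_j$.*
3. *For all $\mathcal T\in\mathbb T$, $\#\mathrm{REFINE}(\mathcal T,\mathcal E(\mathcal T))\lesssim\#\mathcal T$.*

*Proof.* 1. Of two overlapping elements of $\mathcal T$ and $\mathcal T'$, the meet takes the larger and the join takes the smaller. So only conformity needs proof.

Let $T\in\mathcal T$ and $T'\in\mathcal T'$ be intersecting elements, both in the meet or both in the join. Take $x$ in the relative interior of $T\cap T'$. Let $G$ and $G'$ be the subsimplices of $\mathcal T$ and $\mathcal T'$ containing $x$ in their relative interiors.

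A face of a simplex that contains a relative interior point of a convex subset contains that whole subset. Therefore $x\in S\subset S'$ with $S\in\mathcal T$ and $S'\in\mathcal T'$ implies $G\subset G'$. By the choice of $T$ and $T'$, such inclusions of elements occur at $x$ in both directions. Hence $G=G'$. This common face of $T$ and $T'$ contains $T\cap T'$, and so equals it.

2. To construct $\mathrm{REFINE}(\mathcal T,\mathcal M)$, repeatedly bisect, with closure, all simplices having an edge in $\mathcal M$. All these bisections are forced. Each round marks $\lesssim\#\mathcal M$ simplices. The number of rounds is bounded, since a simplex with edge $e$ has volume $\approx|e|^d$. Now apply (M3).

3. The mesh $\mathcal T$ is reached from $\mathcal T_0$ by always marking the current simplices that lie in $B(\mathcal T)$. This uses at most $N(\mathcal T)$ marks. Continue as in part 2 and apply (M3). ∎

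## 4. The counting argument

Let $E:\mathbb T\to[0,\infty)$, let $\mathcal T_0\le\mathcal T_1\le\cdots$, and put $E_k=E(\mathcal T_k)$. Let $m_k\ge0$ and $g_k\ge0$ be numbers, which we think of as the cost and the gain of step $k$. Assume that there are $C_1,\dots,C_4\ge1$ and $\kappa\in(0,1)$ with the following properties.

* **(H1)** $E(\mathcal T_*)\le C_1E(\mathcal T)$ whenever $\mathcal T\le\mathcal T_*$.
* **(H2)** $E(\mathcal T\wedge\mathcal T')\le C_2\,(E(\mathcal T)+E(\mathcal T'))$ for all $\mathcal T,\mathcal T'$.
* **(H3)** $\sum_{j\ge k}g_j\le C_3E_k$ for all $k$.
* **(H4)** If $\mathcal T_*\ge\mathcal T_k$ and $E(\mathcal T_*)\le\kappa E_k$, then $m_kE_k\le C_4\,g_k\,(\#\mathcal T_*-\#\mathcal T_k)$.

Condition (H2) is a weak form of the lower diamond estimate of [DKS] for just two meshes. Put $\delta=\kappa/(2C_1C_2)$.

**Proposition 4.** *For $\mathcal T\in\mathbb T$, let $\mathcal K=\{k:\delta E_k>E(\mathcal T)\}$. Then*
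$$\sum_{k\in\mathcal K}m_k\le\frac{C_3C_4}{\delta}\,N(\mathcal T).$$

*Proof.* For $k\in\mathcal K$, let $k'$ be the first index after $k$ with $E_{k'}\le\delta E_k$, and put $\mathcal S_k=\mathcal T\wedge\mathcal T_{k'}$. If there is no such index, put $k'=\infty$ and $\mathcal S_k=\mathcal T$. In both cases (H1) and (H2) give
$$E(\mathcal T_k\vee\mathcal S_k)\le C_1E(\mathcal S_k)\le2C_1C_2\delta E_k=\kappa E_k .$$

The mesh $\mathcal T_k\vee\mathcal S_k$ has $\#D_k$ more elements than $\mathcal T_k$, where
$$D_k=B(\mathcal S_k)\setminus B(\mathcal T_k)\subset B(\mathcal T).$$
By (H4),
$$\sum_{k\in\mathcal K}m_k\le C_4\sum_{k\in\mathcal K}\frac{g_k}{E_k}\,\#D_k=C_4\sum_{S\in B(\mathcal T)}\ \sum_{k\in\mathcal K:\,S\in D_k}\frac{g_k}{E_k}.$$

Fix $S$ for which the inner sum is nonempty, and let $l$ be its smallest index. If $l'<\infty$, then $S\in B(\mathcal T_{l'})$, so $S\notin D_k$ for $k\ge l'$. Hence every index in the inner sum satisfies $l\le k<l'$, and therefore $E_k>\delta E_l$. By (H3), the inner sum is at most
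$$\frac1{\delta E_l}\sum_{k\ge l}g_k\le\frac{C_3}{\delta}.$$
Summing over the $N(\mathcal T)$ simplices $S$ proves the claim. ∎

To obtain the constant $1$ in (2) we use one more condition.

* **(H5)** For each $\varepsilon>0$ there is $A_\varepsilon$ such that for every $\mathcal T$ some $\mathcal T'\in\mathbb T$ satisfies $\#\mathcal T'\le A_\varepsilon\#\mathcal T$ and $E(\mathcal T')\le\varepsilon E(\mathcal T)$.

**Corollary 5.** *Assume (H1)–(H4) and $N(\mathcal T_k)\le C_5\sum_{j<k}m_j$. Put $C_6=C_3C_4C_5/\delta$. Then*
$$N(\mathcal T_k)>C_6N(\mathcal T)\quad\Longrightarrow\quad E_k\le C_1\delta^{-1}E(\mathcal T).\tag{3}$$
*If also (H5) holds and $E\approx\operatorname{err}^2$, then (2) holds with $C=2+C_6A_\varepsilon$. Here $\varepsilon$ depends only on $C_1/\delta$ and the equivalence constants.*

*Proof.* If $E_k>C_1\delta^{-1}E(\mathcal T)$, then (H1) shows that $0,\dots,k\in\mathcal K$. Proposition 4 gives $N(\mathcal T_k)\le C_6N(\mathcal T)$, which proves (3).

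Now let $\#\mathcal T_k\ge C\#\mathcal T$, and take $\mathcal T'$ from (H5). Then $N(\mathcal T_k)\ge(C-1)\#\mathcal T>C_6N(\mathcal T')$. By (3),
$$\operatorname{err}(\mathcal T_k)^2\lesssim C_1\delta^{-1}\varepsilon\operatorname{err}(\mathcal T)^2.$$
Choose $\varepsilon$ so that the total constant is at most $1$. ∎

## 5. Crouzeix–Raviart estimates in any dimension

We take
$$E(\mathcal T)=\|\sigma-\sigma_{\mathcal T}\|^2+\|hf\|^2 .$$
For Stokes the velocity gradients are trace-free, so
$$\|\sigma-\sigma_{\mathcal T}\|^2=\|\nabla(u-u_{\mathcal T})\|^2+d\|p-p_{\mathcal T}\|^2.$$
Let $v$ be $\Pi f$ times the bubble function of an element $T$. Then $(f,v)=(\sigma-\sigma_{\mathcal T},\nabla v)$, which gives the usual bound
$$h_T\|f\|_T\lesssim\|\sigma-\sigma_{\mathcal T}\|_T+h_T\|f-\Pi f\|_T.$$
Thus $E\approx\operatorname{err}^2$.

Throughout Sections 5 and 6, $\mathcal T\le\mathcal T_*$, and a star marks objects belonging to $\mathcal T_*$.

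### Standard tools

The following constructions are standard; compare [CGS, KS, CP].

**Jumps.** For a matrix field $\tau\in L^2(\Omega)^{r\times d}$ and each pair $e\subset F$ in $\mathcal T$, put
$$(J\tau)_{F,e}=(h_F|F|)^{1/2}\,[\Pi\tau]_F\,t_e .$$
Writing $|\cdot|$ also for the $\ell^2$ norm, we have $|J\tau|\lesssim\|\tau\|$. For $v\in V_{\mathcal T}$, the jump $[v]$ is affine with mean zero on $F$. Hence
$$h_F^{-1}\|[v]\|_F^2\approx\sum_{e\subset F}|(J\nabla v)_{F,e}|^2.$$

**Companion operator.** Given $v\in V_{\mathcal T}$, average its values at interior vertices and set the boundary values to zero. Then add facet bubbles to restore all facet means. This defines $Kv\in V$, and scaling gives
$$h_T^{-2}\|v-Kv\|_T^2+\|\nabla(v-Kv)\|_T^2\lesssim\sum_{F\cap T\ne\emptyset}\ \sum_{e\subset F}|(J\nabla v)_{F,e}|^2.\tag{4}$$
In particular, $\|h^{-1}(v-Kv)\|+\|\nabla Kv\|\lesssim\|\nabla v\|$.

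The same construction applies without boundary conditions to the restriction of $\mathcal T_*$ to one element $T\in\mathcal T$. For a Crouzeix–Raviart function $w$ on this local mesh, it gives $z\in H^1(T)^r$ with the same means as $w$ on all facets of $\mathcal T_*$ in $T$, and
$$\|h_*^{-1}(w-z)\|_T+\|\nabla z\|_T\lesssim\|\nabla w\|_T.\tag{5}$$

**Interpolation.** Define $I:V+V_*\to V_{\mathcal T}$ by preserving facet means. Integration by parts, (5) and Poincaré's inequality give
$$\nabla Iv=\Pi\nabla v,\qquad\|v-Iv\|_T\lesssim h_T\|\nabla(v-Iv)\|_T.\tag{6}$$
Thus $I$ maps $Z$ and $Z_*$ into $Z_{\mathcal T}$. For $v\in V_*$ we have $Iv=v$ on unrefined elements. For Stokes, (6) also transfers the continuous inf-sup condition to $(V_{\mathcal T},Q_{\mathcal T})$.

**Transfer.** Let $\omega$ be the union of the closed simplices in $\mathcal T\setminus\mathcal T_*$. Let $\Lambda$ be the set of pairs $(F,e)$ with $F\cap\omega\ne\emptyset$, and $\mathcal R$ the set of edges occurring in $\Lambda$. Then
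$$\#\mathcal R\le\#\Lambda\lesssim\#\mathcal T_*-\#\mathcal T.\tag{7}$$

The operator $L=I_*K:V_{\mathcal T}\to V_*$ satisfies $ILv=v$, and $Lv=v$ outside $\omega$. On each $T\in\mathcal T$, the difference $Lv-v$ is the local interpolant of $Kv-v$. Hence (4) and (6) give
$$\|h^{-1}(v-Lv)\|+\|\nabla(v-Lv)\|\lesssim|1_\Lambda J\nabla v|.\tag{8}$$

**Lemma 6.** *Let $(W,Y)$ be $(V,Q)$ or $(V_{\mathcal S},Q_{\mathcal S})$ for some $\mathcal S\in\mathbb T$. Let $\tau=G+q\,\mathrm{Id}$ with $q\in Y$ and $G\in L^2(\Omega)^{r\times d}$, where $G$ is trace-free in the Stokes case. Then*
$$\|\tau\|\lesssim\rho+\Delta,\qquad\rho=\sup_{0\ne v\in W}\frac{(\tau,\nabla v)}{\|\nabla v\|},\qquad\Delta=\min_{v\in W}\|G-\nabla v\|.$$

*Proof.* The minimiser $v$ satisfies $\|\nabla v\|\le\|G\|\le\|\tau\|$. Therefore
$$\|G\|^2=(\tau,G-\nabla v)+(\tau,\nabla v)\le\|\tau\|(\Delta+\rho).$$
The inf-sup condition gives $\|q\|\lesssim\rho+\|G\|$. Thus $\|\tau\|^2\lesssim\rho^2+\|\tau\|(\Delta+\rho)$, and the claim follows. ∎

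### Localisation

The next lemma is a best-approximation result in the spirit of [Gu]. For $T\in\mathfrak F$ define the mesh-independent quantity
$$b(T)=\min_{M\in\mathbb R^{r\times d}}\|\sigma-M\|_T^2+h_T^2\|f\|_T^2 .$$

**Lemma 7.** *We have $E(\mathcal T)\approx\sum_{T\in\mathcal T}b(T)$. Consequently, (H1) and (H2) hold.*

*Proof.* Since $\sigma_{\mathcal T}$ is piecewise constant,
$$E(\mathcal T)=\sum_{T\in\mathcal T}b(T)+\|\tau\|^2,\qquad\tau=\Pi\sigma-\sigma_{\mathcal T}=\nabla(Iu-u_{\mathcal T})+(\Pi p-p_{\mathcal T})\mathrm{Id}.$$
For $v\in V_{\mathcal T}$ we have $\Pi\nabla Kv=\nabla v$, and so
$$(\tau,\nabla v)=(\Pi\sigma-\sigma,\nabla Kv)+(f,Kv-v)\lesssim\Big(\sum_{T\in\mathcal T}b(T)\Big)^{1/2}\|\nabla v\|.$$
Lemma 6 with $\Delta=0$ proves the equivalence.

The sum of $b$ over the two children of $T$ is at most $b(T)$, which gives (H1). The inclusion $\mathcal T\wedge\mathcal T'\subset\mathcal T\cup\mathcal T'$ gives (H2). ∎

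### Reliability and summability

**Lemma 8.** *We have $E(\mathcal T)\lesssim\eta_{\mathcal T}^2$ and*
$$\|\sigma_*-\sigma_{\mathcal T}\|^2+\|hf\|_\omega^2\lesssim\eta_{\mathcal T}^2(\mathcal R).\tag{9}$$
*In particular, $E(\mathcal T)-2E(\mathcal T_*)\lesssim\eta_{\mathcal T}^2(\mathcal R)$.*

*Proof.* For $v\in V_*$, (6) gives
$$(\sigma_*-\sigma_{\mathcal T},\nabla v)=(f,v-Iv)\lesssim\|hf\|_\omega\|\nabla v\|.\tag{10}$$
Apply Lemma 6 on $\mathcal T_*$ to $\sigma_*-\sigma_{\mathcal T}$. By (8),
$$\Delta\le\|\nabla(u_{\mathcal T}-Lu_{\mathcal T})\|\lesssim\eta_{\mathcal T}(\mathcal R).$$
Since also $\|hf\|_\omega\le\eta_{\mathcal T}(\mathcal R)$, we obtain (9). The same argument with $\sigma,V,K$ in place of $\sigma_*,V_*,L$ proves the first claim. The last claim follows from (9), the triangle inequality and $\|hf\|^2\le\|h_*f\|^2+\|hf\|_\omega^2$. ∎

**Lemma 9.** *Every sequence $\mathcal S_0\le\mathcal S_1\le\cdots$ in $\mathbb T$ satisfies*
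$$\sum_{j\ge0}\eta_{\mathcal S_j}^2\big(\mathcal E(\mathcal S_j)\setminus\mathcal E(\mathcal S_{j+1})\big)\lesssim E(\mathcal S_0).$$
*Moreover, $\eta_{\mathcal T}^2\approx E(\mathcal T)$, and (H5) holds.*

*Proof. Step 1: discrete efficiency.* Put $w=u_*-u_{\mathcal T}$. We show that
$$\eta_{\mathcal T}^2\big(\mathcal E(\mathcal T)\setminus\mathcal E(\mathcal T_*)\big)\lesssim\|\nabla w\|^2+\|hf\|_\omega^2.\tag{11}$$
Let $e\in\mathcal E(\mathcal T)\setminus\mathcal E(\mathcal T_*)$. All elements containing $e$ are refined, which takes care of the volume terms.

Let $e\subset F\subset T\in\mathcal T$. We claim that some $T'\in B(\mathcal T_*)$, $T'\subset T$, has bisection edge $e$ and a facet $F'$ with $e\subset F'\subset F$. Start with $(T',F')=(T,F)$. The simplex $T'$ is bisected, because it has the edge $e$. If its bisection edge is not $e$, choose an endpoint of the bisection edge as follows: take the vertex opposite $F'$ if it is an endpoint, and otherwise take an endpoint outside $e$. The child that omits this vertex again has a facet between $e$ and $F$. The descent terminates because $B(\mathcal T_*)$ is finite.

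Bisecting $e$ splits $F'$ into halves $F_1$ and $F_2$. They are unions of facets of $\mathcal T_*$, so $[u_*]$ has mean zero on each. Their barycentres differ by $\pm|e|t_e/d$, and $|F_i|\approx|F|$ by (M1). Writing $\langle\cdot\rangle_{F_i}$ for means, we obtain
$$\frac{|e|}{d}\,\big|[\nabla u_{\mathcal T}]_Ft_e\big|=\big|\langle[w]\rangle_{F_1}-\langle[w]\rangle_{F_2}\big|\lesssim h_F^{1-d/2}\sum_{S\in\mathcal T,\ S\supset F}\|\nabla w\|_S .$$
For the last inequality, replace $w|_S$ by the function $z$ from (5), which has the same means on $F_1$ and $F_2$. Then use the trace and Poincaré inequalities on $S$. Squaring, multiplying by $h_F^{d-2}$ and summing proves (11).

*Step 2: telescoping.* We use the energy identity of [CGS, KS]. Put $a(\mathcal T)=\|\nabla u_{\mathcal T}\|^2=(f,u_{\mathcal T})$. Since $Iu_*\in Z_{\mathcal T}$, we have $(\nabla u_{\mathcal T},\nabla u_*)=(f,Iu_*)$. Hence
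$$\|\nabla w\|^2=a(\mathcal T)-a(\mathcal T_*)+2(f,u_*-Iu_*).$$
By (6), $|(f,u_*-Iu_*)|\lesssim\|hf\|_\omega\|\nabla w\|$. Young's inequality and the mesh-size reduction give
$$\tfrac12\|\nabla w\|^2\le a(\mathcal T)-a(\mathcal T_*)+C\|hf\|_\omega^2,\qquad(1-2^{-2/d})\|hf\|_\omega^2\le\|hf\|^2-\|h_*f\|^2 .$$
The same identity with $u$ in place of $u_*$ shows that $\big|a(\mathcal T)-\|\nabla u\|^2\big|\lesssim E(\mathcal T)$.

Sum these inequalities over the pairs $(\mathcal S_j,\mathcal S_{j+1})$, $j<n$, and use (11). The $n$-th partial sum in the lemma is then $\lesssim E(\mathcal S_0)+E(\mathcal S_n)$, which is $\lesssim E(\mathcal S_0)$ by (H1).

*Step 3: consequences.* Let $\mathcal S_0=\mathcal T$, and obtain $\mathcal S_{j+1}$ by refining all edges of $\mathcal S_j$. Then $\sum_j\eta_{\mathcal S_j}^2\lesssim E(\mathcal T)$. The first term and Lemma 8 give $\eta_{\mathcal T}^2\approx E(\mathcal T)$. Furthermore,
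$$nE(\mathcal S_n)\lesssim\sum_{j<n}E(\mathcal S_j)\lesssim E(\mathcal T),$$
and $\#\mathcal S_n\le C^n\#\mathcal T$ by Lemma 3. This is (H5). ∎

## 6. Concentration of the estimator

This section is needed only for Dörfler marking. Diening and Storn [DS] introduced the property in Proposition 11 and proved it for the conforming Poisson discretisation, using fractional Sobolev stability of the Ritz projection. For Crouzeix–Raviart elements we use matrix compression, in the spirit of [CDD1].

Call a family of matrices between $\ell^2$ spaces, indexed by $\mathcal T\in\mathbb T$, *almost sparse* if it is uniformly bounded and has the following property. For every $\varepsilon>0$ there is $n_\varepsilon$ such that each member is within $\varepsilon$, in operator norm, of a matrix with at most $n_\varepsilon$ nonzero entries in each row and column. This property is preserved by linear combinations, products, adjoints, and norm limits that are uniform in $\mathcal T$.

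We identify $H=L^2(\Omega)^{r\times d}$ with $\ell^2$ through the orthonormal Haar basis of $\mathfrak F$. It consists of the matrix units multiplied by
$$|S|^{-1/2}1_S\quad(S\in\mathcal T_0)\qquad\text{or}\qquad|S|^{-1/2}(1_{S_1}-1_{S_2})\quad(S\in\mathfrak F\text{ with children }S_1,S_2).$$
In this basis $\Pi$ is diagonal. Let $P$ be the orthogonal projection of $H$ onto $\nabla Z_{\mathcal T}$.

**Lemma 10.** *The family $JPJ^*$ is almost sparse.*

*Proof. Step 1: a compression criterion.* Let $a_\alpha\in H$ have levels $\ell_\alpha\in\mathbb N_0$ and supports in closed balls $O_\alpha$ of radius $\approx2^{-\ell_\alpha/d}$. Suppose that:

* $\|a_\alpha\|\lesssim1$, and $a_\alpha$ is constant on each simplex of generation $\ell_\alpha$;
* either $\int a_\alpha=0$ or $O_\alpha$ meets $\partial\Omega$;
* the balls of each level have uniformly bounded overlap.

We claim that $\tau\mapsto((\tau,a_\alpha))_\alpha$ is almost sparse.

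Consider the entry $(\psi,a_\alpha)$, where $\psi$ is a Haar function attached to $S$, and put $l=\ell_\alpha-\operatorname{gen}(S)$. The entry vanishes if $l<0$. It also vanishes unless $O_\alpha$ meets the boundary of a child of $S$. Indeed, otherwise $O_\alpha$ is disjoint from $S$, or it lies in the interior of a child, where $\psi$ is constant and $\int a_\alpha=0$. Each remaining entry has size
$$\lesssim|S|^{-1/2}\|a_\alpha\|_{L^1}\lesssim2^{-l/2}.$$

For fixed $l\ge0$, each row has $O(1)$ nonzero entries. Each column has $O(2^{l(d-1)/d})$ nonzero entries, as one sees by comparing the volume of the balls with that of a tubular neighbourhood of $\partial S_1\cup\partial S_2$. By Schur's test, the part of the matrix belonging to $l$ has norm $\lesssim2^{-l/(2d)}$. These norms are summable, and truncation in $l$ proves the claim.

*Step 2: the jump operator.* The components of $J\tau$ are scalar products of $\tau$ with
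$$(h_F|F|)^{1/2}\big(|T|^{-1}1_T-|T'|^{-1}1_{T'}\big)$$
times constant matrices of norm one. Here $T,T'$ are the elements adjacent to $F$, and the second term is absent on the boundary. Take the larger generation of the adjacent elements as the level. Step 1 shows that $J$ is almost sparse.

*Step 3: a multilevel frame.* Let $\varphi_\alpha$ run through the hat functions of the interior vertices of all meshes $\mathcal U_i$, in each of the $r$ components, normalised by $\|\nabla\varphi_\alpha\|=1$. By Step 1 with levels $id$, and by taking adjoints,
$$\Phi c=\sum_\alpha c_\alpha\nabla\varphi_\alpha$$
defines an almost sparse operator $\ell^2\to H$ with range in $\nabla V$.

Let $\pi_i$ be the $L^2$ projection onto the span of the hat functions of $\mathcal U_i$, and let $\pi_{-1}=0$. The classical multilevel estimate for nested quasi-uniform meshes [BY, Os] states that
$$\sum_{i\ge0}4^i\|(\pi_i-\pi_{i-1})v\|^2\lesssim\|\nabla v\|^2\qquad(v\in V).$$
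Expanding these differences in hat functions gives $\nabla v=\Phi c$ with $|c|\lesssim\|\nabla v\|$.

*Step 4: projections.* Suppose that $A$ is almost sparse and that each $y$ in its range has a preimage of norm $\lesssim\|y\|$. Then the spectrum of $AA^*$ lies in $\{0\}\cup[c_0,c_1]$, with uniform constants $c_0,c_1>0$. The orthogonal projection onto the range of $A$ is the uniform limit of $1-(1-AA^*/c_1)^n$, and is therefore almost sparse.

Apply this to $A=\Pi\Phi$. By (6), Step 3 and the identity $\nabla v=\Pi\nabla Kv$, its range is $\nabla V_{\mathcal T}$ and it has uniformly bounded preimages. So the projection $P_V$ onto $\nabla V_{\mathcal T}$ is almost sparse. For Poisson, $P=P_V$.

For Stokes, let $D\tau=d^{-1}(\operatorname{tr}\tau)\mathrm{Id}$. This operator is block diagonal in the Haar basis. The range of $P_VD$ is the orthogonal complement of $\nabla Z_{\mathcal T}$ in $\nabla V_{\mathcal T}$. Since $\operatorname{div}V_{\mathcal T}\subset Q_{\mathcal T}$, it consists of the fields $P_V(q\,\mathrm{Id})$ with $q\in Q_{\mathcal T}$. The discrete inf-sup condition says that $\|q\|\lesssim\|P_V(q\,\mathrm{Id})\|$. Hence the preceding argument applies to $A=P_VD$, and $P_V-P$ is almost sparse.

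In both cases $P$ is almost sparse, and so is $JPJ^*$. ∎

**Proposition 11.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $\mathcal T\le\mathcal T_*$, some set $\mathcal R_\varepsilon\subset\mathcal E(\mathcal T)$ satisfies*
$$\#\mathcal R_\varepsilon\le C_\varepsilon(\#\mathcal T_*-\#\mathcal T),\qquad\eta_{\mathcal T}^2\big(\mathcal E(\mathcal T)\setminus\mathcal R_\varepsilon\big)\le\varepsilon\eta_{\mathcal T}^2+2\eta_{\mathcal T_*}^2 .$$

*Proof.* Put $w=Iu_*-u_{\mathcal T}\in Z_{\mathcal T}$. For $v\in Z_{\mathcal T}$, the identity in (10) and $ILv=v$ give
$$(\nabla w,\nabla v)=(\sigma_*-\sigma_{\mathcal T},\nabla v)=(\sigma_*-\sigma_{\mathcal T},\nabla(v-Lv))+(f,Lv-v).$$
By (8) and (9), $|(\nabla w,\nabla v)|\lesssim\eta_{\mathcal T}\,|1_\Lambda J\nabla v|$. The Riesz representation theorem yields a vector $c$ supported in $\Lambda$ such that
$$|c|\lesssim\eta_{\mathcal T},\qquad(\nabla w,\nabla v)=c\cdot J\nabla v\quad(v\in Z_{\mathcal T}).$$
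Thus $\nabla w=PJ^*c$, and $J\nabla w=JPJ^*c$.

By Lemma 10 and (7), there is a set of pairs $\Lambda'\supset\Lambda$ with
$$\#\Lambda'\le C_\varepsilon(\#\mathcal T_*-\#\mathcal T),\qquad\sum_{(F,e)\notin\Lambda'}|(J\nabla w)_{F,e}|^2\le\tfrac\varepsilon2\eta_{\mathcal T}^2 .$$
Let $\mathcal R_\varepsilon$ consist of the edges occurring in $\Lambda'$. If $e\notin\mathcal R_\varepsilon$, then all elements containing $e$ are unrefined, and $u_{\mathcal T}=u_*-w$ on them. Hence
$$\eta_{\mathcal T}^2(e)\le2\eta_{\mathcal T_*}^2(e)+2\sum_{F\supset e}|(J\nabla w)_{F,e}|^2 .$$
Summing over $e\notin\mathcal R_\varepsilon$ completes the proof. ∎

## 7. Proof of Theorem 1

Apply Corollary 5 with
$$m_k=\#\mathcal M_k,\qquad g_k=\eta_k^2(\mathcal E_k\setminus\mathcal E_{k+1}).$$
Lemma 3 gives the closure bound. Lemma 7 gives (H1) and (H2), and Lemma 9 gives (H3) and (H5). None of these constants depends on the marking. It remains to verify (H4). Let $\mathcal T_*\ge\mathcal T_k$ satisfy $E(\mathcal T_*)\le\kappa E_k$, and put $n=\#\mathcal T_*-\#\mathcal T_k$.

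**Strategies (a) and (b).** Take $\kappa=1/4$. Lemma 8 and (7) give
$$E_k\lesssim\eta_k^2(\mathcal R)\lesssim n\max_e\eta_k^2(e).$$
By (1), $m_kE_k\lesssim\mu^{-1}g_kn$. Thus (H4) holds with $C_4\lesssim1/\mu$. Since $\delta$ does not depend on $\mu$, Corollary 5 gives (2) with $C\lesssim1/\mu$.

**Strategy (c).** Put $\varepsilon=(1-\theta)/2$. Since $\eta^2\approx E$, we can choose $\kappa$, depending only on $\theta$ and the mesh constants, so that $2\eta_{\mathcal T_*}^2\le\varepsilon\eta_k^2$. Then the set $\mathcal R_\varepsilon$ of Proposition 11 satisfies $\eta_k^2(\mathcal R_\varepsilon)\ge\theta\eta_k^2$. Therefore $m_k\le C_{\rm mark}C_\varepsilon n$. Together with $g_k\ge\theta\eta_k^2\gtrsim\theta E_k$, this is (H4). ∎

## 8. Conforming elements

Let $X_{\mathcal T}\subset H^1_0(\Omega)$ be the Lagrange space of degree $\nu$. Constants may now depend on $\nu$ and the marking parameters. Veeser's localisation theorem [Ve] states that, for $u\in H^1_0(\Omega)$,
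$$\min_{v\in X_{\mathcal T}}\|\nabla(u-v)\|^2\approx\sum_{T\in\mathcal T}\ \min_{q\in\mathbb P_\nu}\|\nabla(u-q)\|_T^2.\tag{12}$$

*Proof of Theorem 2.* By (12), $\operatorname{err}(\mathcal T)^2$ is equivalent to a sum of mesh-independent element contributions, and this sum does not increase under bisection. So (H1) and (H2) follow as in Lemma 7, for every $E\approx\operatorname{err}^2$.

We use two classical facts [CKNS, CFPP]. First, $\eta_{\mathcal T}\approx\operatorname{err}(\mathcal T)$. Second, every sequence satisfying the Dörfler criterion converges linearly: $\eta_{k+j}^2\lesssim\gamma^j\eta_k^2$ for some $\gamma<1$. Marking all elements, starting from $\mathcal T$, gives (H5). We take $m_k=\#\mathcal M_k$, so the closure bound follows from (M3).

*Case 1.* Take $E(\mathcal T)=\eta_{\mathcal T}^2$ and $g_k=E_k$. Linear convergence gives (H3). Diening and Storn prove the following extended comparison lemma for this discretisation [DS, §§2.3 and 3]. For each $\theta<1$ there are $\kappa_\theta\in(0,1)$ and $C_\theta$ such that, if $\mathcal T\le\mathcal T_*$ and $\eta_{\mathcal T_*}^2\le\kappa_\theta\eta_{\mathcal T}^2$, then some set of at most $C_\theta(\#\mathcal T_*-\#\mathcal T)$ elements satisfies the Dörfler criterion on $\mathcal T$. By the quasi-minimality of $\mathcal M_k$, this gives (H4).

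*Case 2.* Take $E(\mathcal T)=\|\nabla(u-u_{\mathcal T})\|^2+\|hf\|^2\approx\operatorname{err}(\mathcal T)^2$ and $g_k=\eta_k^2(\mathcal M_k)$. The discrete efficiency and reliability estimates in [Li, §§2 and 4] state that
$$g_k\lesssim E_k-E_{k+1},\qquad E_k-E(\mathcal T_*)\lesssim(\#\mathcal T_*-\#\mathcal T_k)\max_T\eta_k^2(T)\quad(\mathcal T_*\ge\mathcal T_k).$$
The first gives (H3). Since $g_k\ge\mu\,m_k\max_T\eta_k^2(T)$, the second gives (H4) with $\kappa=1/2$.

In both cases Corollary 5 applies. ∎

The next result uses the four axioms of adaptivity of [CFPP]: stability, reduction, general quasi-orthogonality and discrete reliability. We take $\|\nabla(u_{\mathcal T}-u_{\mathcal T_*})\|$ as the distance in these axioms.

**Theorem 12.** *Suppose that approximations $u_{\mathcal T}\in X_{\mathcal T}$ of $u\in H^1_0(\Omega)$ and an elementwise estimator satisfy the four axioms, and that*
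$$\|\nabla(u-u_{\mathcal T})\|\lesssim\eta_{\mathcal T},\qquad\|\nabla(u-u_{\mathcal T})\|\lesssim\min_{v\in X_{\mathcal T}}\|\nabla(u-v)\|.$$
*Use quasi-minimal Dörfler marking with $\theta$ below the threshold $\theta_\star$ of [CFPP]. Then there is $C$, depending also on the constants in these hypotheses, such that $\eta_k\le C\eta_{\mathcal T}$ whenever $C\#\mathcal T\le\#\mathcal T_k$.*

*Proof.* Take $E(\mathcal T)=\eta_{\mathcal T}^2$, $g_k=E_k$ and $m_k=\#\mathcal M_k$. The axioms imply quasi-monotonicity of the estimator, linear convergence, and, for $\theta<\theta_\star$, the comparison lemma stated in Case 1 [CFPP, Lemma 3.5, Theorem 4.1, Proposition 4.12]. These give (H1), (H3) and (H4).

For (H2), let $\mathcal S=\mathcal T\wedge\mathcal T'$, so that $\mathcal S\subset\mathcal T\cup\mathcal T'$. The two additional hypotheses and (12) give $\|\nabla(u-u_{\mathcal S})\|\lesssim\eta_{\mathcal T}+\eta_{\mathcal T'}$. Stability on common elements then yields
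$$\eta_{\mathcal S}(\mathcal S\cap\mathcal T)\lesssim\eta_{\mathcal T}+\|\nabla(u_{\mathcal T}-u_{\mathcal S})\|\lesssim\eta_{\mathcal T}+\eta_{\mathcal T'} .$$
The same bound holds on $\mathcal S\cap\mathcal T'$, which proves (H2). Now apply (3). ∎

Theorem 12 applies, for example, to the coercive nonsymmetric problems with variable coefficients treated in [FFP].

**Scope.** As in [KS], the discrete problems are solved exactly, the error includes data oscillation, and optimality refers to the number of elements. We do not treat elementwise maximum marking with only one bisection per marked element. For that variant, [Li] proves optimal rates up to a logarithmic factor.

## References

[BDD] P. Binev, W. Dahmen, R. DeVore, Adaptive finite element methods with convergence rates, *Numer. Math.* 97 (2004), 219–268.

[BM] R. Becker, S. Mao, Quasi-optimality of adaptive nonconforming finite element methods for the Stokes equations, *SIAM J. Numer. Anal.* 49 (2011), 970–991.

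[BMS] R. Becker, S. Mao, Z. Shi, A convergent nonconforming adaptive finite element method with quasi-optimal complexity, *SIAM J. Numer. Anal.* 47 (2010), 4639–4659.

[BY] F. Bornemann, H. Yserentant, A basic norm equivalence for the theory of multilevel methods, *Numer. Math.* 64 (1993), 455–476.

[CDD1] A. Cohen, W. Dahmen, R. DeVore, Adaptive wavelet methods for elliptic operator equations: convergence rates, *Math. Comp.* 70 (2001), 27–75.

[CDD2] A. Cohen, W. Dahmen, R. DeVore, Orthogonal matching pursuit under the restricted isometry property, *Constr. Approx.* 45 (2017), 113–127.

[CFPP] C. Carstensen, M. Feischl, M. Page, D. Praetorius, Axioms of adaptivity, *Comput. Math. Appl.* 67 (2014), 1195–1253.

[CGS] C. Carstensen, D. Gallistl, M. Schedensack, Discrete reliability for Crouzeix–Raviart FEMs, *SIAM J. Numer. Anal.* 51 (2013), 2935–2955.

[CKNS] J. M. Cascón, C. Kreuzer, R. H. Nochetto, K. G. Siebert, Quasi-optimal convergence rate for an adaptive finite element method, *SIAM J. Numer. Anal.* 46 (2008), 2524–2550.

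[CP] C. Carstensen, S. Puttkammer, How to prove the discrete reliability for nonconforming finite element methods, *J. Comput. Math.* 38 (2020), 142–175.

[CPR] C. Carstensen, D. Peterseim, H. Rabus, Optimal adaptive nonconforming FEM for the Stokes problem, *Numer. Math.* 123 (2013), 291–308.

[DGS] L. Diening, L. Gehring, J. Storn, Adaptive mesh refinement for arbitrary initial triangulations, *Found. Comput. Math.*; arXiv:2306.02674.

[DKS] L. Diening, C. Kreuzer, R. Stevenson, Instance optimality of the adaptive maximum strategy, *Found. Comput. Math.* 16 (2016), 33–68.

[DS] L. Diening, J. Storn, Optimal AFEM convergence for any bulk parameter smaller than one, arXiv:2610.39719 (2026).

[FFP] M. Feischl, T. Führer, D. Praetorius, Adaptive FEM with optimal convergence rates for a certain class of nonsymmetric and possibly nonlinear problems, *SIAM J. Numer. Anal.* 52 (2014), 601–625.

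[Gu] T. Gudi, A new error analysis for discontinuous finite element methods for linear elliptic problems, *Math. Comp.* 79 (2010), 2169–2189.

[IP] M. Innerberger, D. Praetorius, Instance-optimal goal-oriented adaptivity, *Comput. Methods Appl. Math.* 21 (2021); arXiv:1907.13035.

[KS] C. Kreuzer, M. Schedensack, Instance optimal Crouzeix–Raviart adaptive finite element methods for the Poisson and Stokes problems, *IMA J. Numer. Anal.* 36 (2016); arXiv:1404.3065.

[Li] Y. Li, Rate optimality of AFEM with maximum marking, arXiv:2611.03387 (2026).

[Os] P. Oswald, *Multilevel Finite Element Approximation*, Teubner, 1994.

[St07] R. Stevenson, Optimality of a standard adaptive finite element method, *Found. Comput. Math.* 7 (2007), 245–269.

[St08] R. Stevenson, The completion of locally refined simplicial partitions created by bisection, *Math. Comp.* 77 (2008), 227–241.

[Ve] A. Veeser, Approximating gradients with continuous piecewise polynomial functions, *Found. Comput. Math.* 16 (2016), 723–750.

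[Zh] T. Zhang, Sparse recovery with orthogonal matching pursuit under RIP, *IEEE Trans. Inform. Theory* 57 (2011), 6215–6221.
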